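\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vk}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\sC}{{\sf C}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}

\begin{document}

\title{Existence of the ultraviolet renormalon in $\vp^4_4$-theory
with $N\ge 2$ components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that 't~Hooft's first ultraviolet renormalon is present in the
massless $O(N)$-symmetric $\vp^4_4$-theory for every fixed $N\ge2$.
For the Adler function of the operator $(\vp_1+i\vp_2)^k$, with $k$ fixed
and large enough, the sum of all renormalized graphs of order $n$ is
asymptotic to a strictly positive constant times
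$\Gamma(n+\vk)(\beta_1/2)^n$. Here $\beta_1$ is the one-loop coefficient of
the $\beta$-function and $\vk$ is explicit. The Borel transform is therefore
singular at $2/\beta_1$, and the series is not Borel summable. The proof uses
flow equations. Cancellations are excluded by showing that the strength of the
singularity is governed by a saddle point at weak coupling.
\end{abstract}

\section{Introduction}

Renormalized perturbation theory in four dimensions is believed to diverge for
two independent reasons. The first is the factorial growth of the number of
graphs. It is tied to instantons [Li] and should produce a singularity of the
Borel transform on the negative axis. The second is the factorial growth of
single graphs containing long chains of bubbles [GN], [La]. From these graphs
't~Hooft [tH] inferred a singularity on the positive axis, the first
ultraviolet renormalon. If the $\beta$-function starts as $\beta_1\la^2$, it
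should lie at
\[
T=2/\beta_1\ .
\]
This is the singularity which would obstruct Borel summation.

The rigorous literature supplies upper bounds. De Calan and Rivasseau [CR]
proved that the Borel transform of $\vp^4_4$-theory converges in a disc, and
the massless case followed in [CPR]. Building on [MNRS], David, Feldman and
Rivasseau [DFR] showed that in the massive theory the radius of this disc is at
least $T$. Proofs of local existence by flow equations were given by Keller
[Ke] and by Kopper [Ko], whose bounds also control large momenta and the number
of legs. These bounds do not say that there is a singularity at $T$. As is
stressed in [Ko], renormalized amplitudes have both signs, and a lower bound
has to exclude cancellations among them.

The renormalization group predicts the position of the singularity and its
exponent [Pa], [BD]. It does not predict the constant in front, which receives
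contributions from every order [Be]. This constant is accessible when the
number $N$ of field components is large; see the discussion in [DFR] and [Ri].
For a given small $N$ we know of no proof that it differs from zero in any
correlation function. It has even been argued that renormalons cancel
altogether [Su], and their competition with instantons is still under study
[DM], [Sh].

We prove that the renormalon is present for every $N\ge2$. This includes the
complex scalar field and the four-component scalar sector of the standard
model, in the massless limit. We consider the two-point function of the local
operator $\phi^k$, where $\phi=(\vp_1+i\vp_2)/\sqrt2$, and differentiate it in
momentum space until all subtraction constants disappear. The result is the
analogue of the Adler function. For all sufficiently large $k$ its coefficients
satisfy
\[
D_{k,n}\sim {\rm const}\cdot\Gamma(n+\vk)\,T^{-n}\quad(n\to\infty)\ ,\qquad
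{\rm const}>0\ ,
\]
with $\vk$ given in (\ref{kappa}) below. No class of graphs is selected and no
expansion in $1/N$ is made.

The idea is as follows. The constant has the form
$\sum_nf_nT^n/\Gamma(n+\vk)$, where $f$ is built from the correlation function
in position space. Such a sum is a contour integral with a saddle point at the
coupling $\la=T/\vk$. The anomalous dimension of $\phi^k$ makes $\vk$ of order
$k^2$, so the saddle point lies at weak coupling, and there it can be
evaluated. This requires bounds with exactly the rate $T^{-n}$ and with good
control of the dependence on $k$. We obtain the rate from a scalar majorant of
the flow equation, for a cutoff which is nearly sharp in position space.

Several tools are borrowed. Scalar majorants of flow equations go back to
Brydges and Kennedy [BK]. We split kernels into local terms and interpolated
remainders as in [GMR]. Our weights for the legs of $\phi^k$ are reminiscent of
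the expansions of [KT] for gapped ground states. That large charge simplifies
the $O(N)$ model is known from semiclassical work [BCMR].

The result has limits. It does not cover $N=1$, the massive theory, small $k$,
or the Schwinger functions of the elementary field. We do not compute how large
$k$ has to be.

Section 2 sets up the flow equations and the correlation functions. Section 3
contains the auxiliary estimates. Section 4 states the results and proves them.

\section{Flow equations and correlation functions}

We fix $N\ge2$. The interaction is $\frac{\la}{4!}\int(\vp\cdot\vp)^2$, and all
quantities are formal power series in $\la$. We write
$\beta=\sum_{l\ge1}\beta_l\la^{l+1}$ for the $\beta$-function and
$\gamma=\gamma_1\la+\dots$ for the anomalous dimension of $\phi^k$. The
universal coefficients are
\[
\beta_1=\frac{N+8}{48\pi^2}\ ,\qquad \beta_2=-\frac{3N+14}{768\pi^4}\ ,\qquad
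\gamma_1=\frac{k(k-1)}{48\pi^2}\ .
\]
Thus $T=96\pi^2/(N+8)$. The letter $C$ denotes constants which may depend on
$N$ and on the cutoff, but not on $k$, on the order, or on the parameter $A$
introduced below. We put $(x)_n=\Gamma(x+n)/\Gamma(x)$, and $f\ll g$ means
inequality of all coefficients.

\medskip\noindent
{\it The flow.} Let $c\ge0$ be a smooth radial function supported in
$0<|x|<1$, with $\int_0^\infty c(\rho)\rho\,d\rho=1/4\pi^2$. The regularized
propagator is
\[
\sC_{r_0,r_1}(x)=\int_{r_0}^{r_1}c(x/r)\,r^{-3}dr\ ,\qquad
\sC_{0,\infty}(x)=\frac1{4\pi^2x^2}\ .
\]
Only Wick's rule is used, so $c$ need not be of positive type. For $\eps>0$ put
$a=e^{\eps}\sup c$ and $b=e^{2\eps}\int c$. If $c$ is close to $1/2\pi^2$ times
the indicator of the unit ball and $\eps$ is small, then $ab$ is close to
$1/8\pi^2$. Since $T<32\pi^2/3$ for $N\ge2$, we can and do arrange that
\begin{equation}
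W_c:=\frac4{3ab}>T\ . \label{margin}
\end{equation}

Let $-V$ be the effective interaction at the length scale $r=e^\tau$, written
in units of $r$. It obeys Polchinski's equation [Po], and an operator insertion
$Y$ obeys its linearization:
\[
\pa_\tau V=\cD V+\tfrac12\Delta V+\tfrac12(V,V)\ ,\qquad
\pa_\tau Y=\cL Y:=\cD Y+\tfrac12\Delta Y+(V,Y)\ .
\]
Here $\Delta=\langle\frac{\delta}{\delta\vp},c\frac{\delta}{\delta\vp}\rangle$,
$(F,G)=\langle\frac{\delta F}{\delta\vp},c\frac{\delta G}{\delta\vp}\rangle$
and $e^{\tau\cD}F[\vp]=F[e^{-\tau}\vp(e^{-\tau}\cdot)]$. Field-independent
terms of $V$ are dropped. Since $c$ vanishes near the origin, {\it $\Delta$
annihilates every local functional}.

\medskip\noindent
{\it Kernels.} A kernel with $m$ {\it pairs} is a finite sum of expressions
\[
\int d\nu\ \prod_{i=1}^m\pa^{\alpha_i}\vp(x_i)\cdot\pa^{\alpha_i'}\vp(x_i')\ ,
\]
where $\nu$ is a compactly supported measure. A {\it bulk} kernel is in
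addition integrated over translations. A {\it charged} kernel is not, and has
$k$ further legs $\pa^{\alpha}\phi(y_1),\dots,\pa^{\alpha'}\phi(y_k)$. No leg
will carry more than five derivatives. The {\it dimension} $D$ is the number of
legs plus the number of derivatives. The {\it depth} of a charged kernel is
$d=D-k$. A charged leg is a {\it ground leg} if it equals $\phi(0)$, and is
{\it excited} if it carries a derivative.

Let $\delta$ be the diameter of the set of all points, the origin included in
the charged case, plus $\sum|x_i-x_i'|+\sum|y_i|$. The norm of a kernel is
\[
\|F\|=\sum K^{\#\,{\rm derivatives}}\int e^{\eps\delta}\,d|\nu|\ .
\]
It always refers to the representation which our construction produces. The
constant $K$ is chosen so that
$\|\pa^\alpha c\|_p\le K^{|\alpha|}\|c\|_p$ for $|\alpha|\le10$ and
$p=1,\infty$. A contraction joins two index lines. It increases $\delta$ by at
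most $1$ inside a kernel, and by at most $2$ if it attaches a bulk kernel. This
gives the following rules.
\begin{itemize}
\item For $\tau\ge0$, $e^{\tau\cD}$ has norm at most $e^{(4-D)\tau}$ on bulk
kernels and at most $e^{-D\tau}$ on the others.
\item The contractions in $\frac12\Delta F$ among $m$ pairs have total norm at
most $a\,m(2m-2+N)\|F\|$. The contraction of a charged leg with a leg of a pair
has norm at most $a\|F\|$. Two charged legs have zero contraction.
\item Contracting a given leg of $F$ with a bulk kernel $G$ which has $m'$
pairs gives norm at most $2bm'\|F\|\,\|G\|$.
\end{itemize}

\medskip\noindent
{\it The renormalized theory.} In the massless theory $V$ depends on $\tau$
only through the running coupling, $\pa_\tau\la=-\beta(\la)$. We write
$V=V^0+U$, where
\[
V^0=\sum_{m\ge2}\la^{m-1}V^0_m\ ,\qquad
U=\sum_{m,l\ge1}\la^{m-1+l}\,U_{m,l}\ ,
\]
and $m$ is the number of pairs. The tree part is given by
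$V^0_2=-\frac1{24}\int(\vp\cdot\vp)^2$ and $-\cD V^0=\frac12(V^0,V^0)$, where
$(-\cD)^{-1}=\int_0^\infty e^{\tau\cD}d\tau$. The loop part has no local term
$\int(\vp\cdot\vp)^2$ and solves
\begin{equation}
-\cD U=\beta\pa_\la U+\tfrac12\Delta U+(V^0,U)+\tfrac12(U,U)
+\beta\pa_\la V^0+\tfrac12\Delta V^0\ . \label{U}
\end{equation}
By Lemma 1 below, the right side splits into local terms of dimension at most
$6$ and {\it remainders} of dimension at least $7$. Local terms of odd
dimension vanish by reflection symmetry. Those of dimension $2$ and $6$ are
called {\it critical}; on them $\cD=\pm2$. The critical terms and the
remainders of $U$ are found by inverting $\cD$. The local quartic part of
(\ref{U}) determines $\beta_l$. Finally $U$ contains a kinetic term
$\sum z_l\la^l\int(\pa\vp)^2$, and the kinetic part of (\ref{U}) at order
$\la^{l+1}$ determines $\beta_1l\,z_l$.

The recursion goes up in $l$, and for fixed $l$ up in $m$. The equation for
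$z_l$ contains $U_{2,l}$, which depends on $z_l$ through a multiple of
$\int(\vp\cdot\vp)\,\vp\cdot(\sC_{0,1}*\Box\vp)$. But this term does not affect
$\beta_l$, and $\Delta$ maps it to a multiple of $\int\vp\cdot\vp$. The
one-loop mass term vanishes, so $z_l$ does not enter its own equation through
$(U,U)$ either. The recursion is therefore well defined.

The insertion of $\phi^k$ is the series $\cO=\sum\la^{m+l}\cO_{m,l}$ of charged
kernels whose part of depth zero is $\phi(0)^k$ and which solves
\begin{equation}
(\cL+\beta\pa_\la+k+\gamma)\,\cO=0\ . \label{O}
\end{equation}
The part of depth zero of (\ref{O}) determines $\gamma$. On the other parts we
invert $\cD+k$, going up in $m+l$ and for fixed $m+l$ down in $m$. By Lemma 1
these parts are local terms of depth $2$, again called critical, and remainders
of depth at least $3$.

All irrelevant terms have been integrated from $r=0$. So $V$ and $\cO$ are the
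usual renormalized functionals, that is, the order by order limits of cutoff
theories with local counterterms [Po], [KKS], [KK1], [KK2]. The expansion
parameter is the coupling at $r=1$.

\medskip\noindent
{\it Correlation functions.} Let $Y$ be an insertion made of pairs. Here we
also allow pairs $\vp\cdot M\vp$ with a matrix of norm at most $1$, such as
$\phi\,\bar\phi$. Under the flow its field-dependent part decays in each order
like $e^{-2\tau}$ times a polynomial in $\tau$. The limit of its
field-independent part is the expectation value $E(Y)$. This is constant along
the flow, so for $Y$ independent of $\la$
\begin{equation}
E(\cL Y)=\beta\pa_\la E(Y)\ . \label{E}
\end{equation}

By induction, the kernels of order $n$ in $V$ have diameter at most $n-1$, and
those in $\cO$ are supported within distance $n$ of the origin. Let $\cO_x$ be
the translate of $\cO$. For $|x|\ge n+2$ the term $(\cO_x,\bar\cO_0)$ vanishes
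up to order $n$, and the double insertion is just the product. Hence
$G_k(x)=\langle\phi^k(x)\bar\phi^k(0)\rangle$ is given by
\begin{equation}
G_k(x)=E(\cO_x\bar\cO_0)+O(\la^{n+1})\qquad(|x|\ge n+2)\ . \label{fact}
\end{equation}
Independence of the scale $r$ gives, for all $x\ne0$,
\begin{equation}
G_k(x)=\frac{k!}{(4\pi^2x^2)^k}\ (x^2)^{-\cH}F_k\ ,\qquad
\cH=\tfrac12\beta\pa_\la+\gamma\ , \label{CS}
\end{equation}
with a real series $F_k=\sum F_{k,n}\la^n=1+O(\la)$.

The Fourier transform $\hat G_k$ is defined up to a polynomial of degree
$2k-4$. The {\it Adler function} $D_k=\sum D_{k,n}\la^n$ is
$(-d/dp^2)^{k-1}\hat G_k$ at $p^2=1$, normalized by $D_{k,0}=1$. The Fourier
transform of $|x|^{-2s}$ is $\pi^24^{2-s}(p^2)^{s-2}\,\Gamma(2-s)/\Gamma(s)$.
With $s=k-u$ this gives
\begin{equation}
D_k=\Phi(-\cH)F_k\ ,\qquad
\Phi(u)=\frac{4^u\,\Gamma(1+u)\Gamma(k)}{\Gamma(k-u)}
=\frac1{4k(1+u)}+\Phi_1(u)\ , \label{Adler}
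\end{equation}
where $\Phi_1$ is analytic for $|u|<2$.

\section{Auxiliary estimates}

\noindent
{\it Lemma 1}: Each of the following operations increases the norm by at most a
factor $C$.\\
a) Splitting one charged leg without derivative into a ground leg and an
excited leg.\\
b) Splitting a bulk kernel of dimension at most $6$ into local terms of
dimension at most $6$ and a kernel of dimension $7$.\\
c) Splitting a charged kernel of depth $1$ or $2$, with only ground and excited
charged legs, into local terms of depth at most $2$ and a kernel of depth $3$.
The numbers of pairs and of excited legs are unchanged.\\[.1cm]
{\it Proof}: For a) write
$\phi(y)=\phi(0)+\int_0^1y\cdot\pa\phi(ty)\,dt$ and use
$\int_0^1|y|e^{\eps t|y|}dt\le e^{\eps|y|}/\eps$. For b) and c) contract all
points by a factor $t$, towards one of the legs in b) and towards the origin in
c). Apply Taylor's formula at $t=0$. At most six legs move, so each derivative
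in $t$ gives a factor at most $C\delta$. For the remainder of order $p$ use
\[
\int_0^1\frac{(1-t)^{p-1}}{(p-1)!}\ \delta^pe^{\eps t\delta}\,dt
\le\eps^{-p}e^{\eps\delta}\ .
\]
\qed

\noindent
{\it Lemma 2}: Let $q(\xi)=\sum q_i\xi^i$ solve $q=\frac b6\xi(1+q/2)^3$. Then
$2b\sum_mm\|V^0_m\|\xi^{m-1}\ll q$. There are power series $X(W)=aW+\dots$ and
$J(W)=1+\dots$, with nonnegative coefficients and convergent for $|W|<W_c$,
such that
\begin{equation}
X'=\frac a{1-q(X)}\ ,\qquad J=\frac{WX'^2}{aX}\ . \label{XJ}
\end{equation}
For $0\le\xi<X(W_c)$ the series $q$ converges and $q(\xi)<1$.\\[.1cm]
{\it Proof}: The $\|V^0_m\|$ are bounded by the coefficients of the solution
$v=\xi^2/24+\dots$ of $2\xi v'-4v=2b\xi v'^2$. For $q=2bv'$ this equation gives
$\xi q'(1-q)=q(1+q/2)$, which integrates to the stated relation. With
$\kappa=(1-W/W_c)^{1/3}$ put $X=\frac4{9b}(1-\kappa)(2+\kappa)^2$. Then
\[
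q(X)=\frac{2(1-\kappa)}{2+\kappa}\ ,\qquad
X'=\frac a3\Bigl(1+\frac2\kappa\Bigr)\ ,\qquad
J=\frac13\Bigl(1+\frac1\kappa+\frac1{\kappa^2}\Bigr)\ .
\]
All claims follow, since $1/\kappa$ has positive coefficients. \qed

By (\ref{margin}) we can fix $R$ with $T<R<W_c$. Put $q_R=q(X(R))<1$. Let
$A\ge4$. We call weights $\sigma(j,l)\ge0$ {\it admissible} if
\[
\sigma(j+1,l)\le R\,\sigma(j,l)\ ,\qquad
(A+j)\,\sigma(j,l+1)\le\frac TR\,\sigma(j+1,l)\ .
\]
We regard $\sigma$ as the linear functional
$W^j\hbar^l\mapsto\sigma(j,l)$. For a series $f(\xi,\hbar)$ we put
$[f]=\sigma\bigl(Jf(X,\hbar)\bigr)$. In the applications $\xi$ counts pairs and
$\hbar$ counts loops.

\medskip\noindent
{\it Lemma 3}: There are $M\ge5$ and $\eps_0>0$ such that the following holds
for all admissible weights and all $v=\xi^\mu\hbar^l$.\\
a) $[qv]\le q_R[v]$, and $[\hbar v/\xi]\le[v]/(aA)$ if $\mu\ge1$.\\
b) If $m\ge M$ and $\mu\in\{m-1,m\}$, then
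\[
2m\,[qv]+a\,m(2m-2+N)\,[\hbar v/\xi]\le\bigl(2m(1-\eps_0)-6\bigr)[v]\ .
\]
{\it Proof}: Part a) follows from admissibility and $X\gg aW$. By (\ref{XJ}),
with $\xi=X$,
\[
\mu J(1-q)\,v=W\pa_Wv\ ,\qquad
a\mu(\mu-1)\,Jv/\xi=WX'^2\pa_\xi^2v\ll W\pa_W^2v\ .
\]
Admissibility gives
$\sigma(\hbar W\pa_W^2v)\le\frac TR\,\sigma(W\pa_Wv)$. Therefore
\[
[qv]+a(\mu-1)[\hbar v/\xi]\le[v]-\Bigl(1-\frac TR\Bigr)[(1-q)v]
\le(1-2\eps_0)[v]\ ,
\]
where $2\eps_0=(1-T/R)(1-q_R)$. Since $(m-1+N/2)/(\mu-1)\to1$, part b) follows
for large $M$. \qed

Our main example of admissible weights is $\sigma(j,l)=R^jT^l/(A+j)_l$. We
denote the corresponding bracket by $[\,\cdot\,]_A$. For series in $\la$ alone
we use the algebra norm
\[
|f|_A=\sum_n|f_n|\,\frac{T^n}{(A)_n}\ ,
\]
which is equivalent to $[\,\sum|f_n|\hbar^n]_A$, uniformly in $A$. Both
expressions decrease with $A$.

\medskip\noindent
{\it Lemma 4}: Let $f,g$ have nonnegative coefficients. Let $v=\xi^\mu\hbar^l$
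and $n=\mu+l$.\\
a) $[fg]_A\le[f]_A[g]_A$. If $f$ has no constant term, then
$[fg]_A\le[f]_A[g]_{A+1}$. If $\hbar$ divides $f$ and $g$, then
$[fg]_A\le2[f]_{A+1}[g]_{A+1}$.\\
b) $\beta_1n[\hbar v]_A\le2[v]_A$. If $\mu\le2$, then
$\beta_1n[\hbar v]_A\le2[v]_A-[v]_{A+1}$.\\
c) For $l'\ge2$,
$\ n[\hbar^{l'}v]_A\le C\min(n,A)\,[v]_{A+1}\,T^{l'}/(A+1)_{l'}$.\\[.1cm]
{\it Proof}: a) As $J\gg1$, it suffices to compare the weights of monomials
$W^{j_i}\hbar^{l_i}$. With $B=A+j_1+j_2$ we have
$(B)_{l_1+l_2}=(B)_{l_1}(B+l_1)_{l_2}$, which gives the first two claims. For
$l_1,l_2\ge1$ the third follows from
\[
(B+1)_{l_1}=(B)_{l_1}\frac{B+l_1}B\ ,\qquad
(B+1)_{l_2}\le(B+l_1)_{l_2}\frac{B+1}{B+l_1}\ .
\]
b) Only $j\ge\mu$ occurs. The factor $\beta_1n\hbar$ multiplies $\sigma(j,l)$
by $2n/(A+j+l)$. The shift $A\to A+1$ multiplies it by $(A+j)/(A+j+l)$.\\
c) We may assume $n\ge1$. The quotient of the weights on the two sides is
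\[
\frac{T^{l'}}{(A+j)(A+j+l+1)_{l'-1}}\le
\frac{(A+1)(A+2)}{A(A+n+1)}\ \frac{T^{l'}}{(A+1)_{l'}}\ .
\]
\qed

\noindent
{\it Lemma 5}: $F_{k,n}$ is a polynomial in $k$ of degree at most $2n$. Its
coefficient of $k^{2n}$ is $\rho_0^n/n!$, with a real number
$\rho_0$.\\[.1cm]
{\it Proof}: The series with these properties, for some $\rho_0$, form a class
which is closed under products and quotients. It is also closed under limits
and under substitutions $\la\to\la+O(\la^2)$ independent of $k$. Start the flow
at a small scale $r_0$, with the interaction $V$ and the bare insertion
$\phi(0)^k$. At scale $1$ the part of depth zero is $Z\phi(0)^k$. All other
parts are damped, so after division by $Z$ the insertion tends to $\cO$ in each
order as $r_0\to0$. It thus suffices to treat $Z$ and the bare correlation
function, divided by their free values.

Both are sums of graphs with $k$ open index lines. A graph in which $j$ of
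these lines meet interaction vertices has the factor $k(k-1)\cdots(k-j+1)$. A
vertex of order $n'$ has at most $n'+1\le2n'$ pairs, so $j\le2n$. Equality
holds only for $n$ quartic vertices of first order, each of which joins two
lines met by no other vertex. These graphs give $\rho_0^n/n!$. \qed

\noindent
{\it Lemma 6}: Let $\vk\to\infty$. Let $\Theta$ and $F$ be real polynomials
which depend on $\vk$. Suppose that, uniformly in $|y|\ge1/2$,
\[
|\Theta(T/\vk y)|\le\theta=o(\vk)\ ,\qquad F(T/\vk y)\to e^{\rho/y}
\]
with $\rho$ real. Then the coefficients of $f=e^\Theta F$ satisfy
$\sum_nf_nT^n/(\vk)_n\ge\frac12e^{\rho-\theta}$ for large $\vk$.\\[.1cm]
{\it Proof}: Put $\psi(y)=y-\log y+\Theta(T/\vk y)/\vk$. By Laplace's integral
for $1/\Gamma$ the sum equals
\[
\frac{\Gamma(\vk)\,\vk^{1-\vk}}{2\pi i}\int_{{\rm Re}\,y=y_0}
e^{\vk\psi(y)}F(T/\vk y)\,dy\ .
\]
Near $y=1$ the function $\psi$ converges to $y-\log y$ with all derivatives. So
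it has a real critical point $y_0\to1$, with $\psi''(y_0)\to1$. On the line
${\rm Re}\,y=y_0$ we have
$|e^{\vk(\psi(y)-\psi(y_0))}|\le e^{2\theta}|y/y_0|^{-\vk}$. Hence only a fixed
small neighbourhood of $y_0$ contributes. By Laplace's method and Stirling's
formula the sum is asymptotic to $e^{\rho}e^{\vk(\psi(y_0)-1)}$. Finally
$\psi(y_0)\ge1-\theta/\vk$. \qed

\section{Large order bounds and the renormalon}

The exponent of the singularity is
\begin{equation}
\vk=\frac{2\gamma_1}{\beta_1}+\frac{2\beta_2}{\beta_1^2}
=\frac{2k(k-1)}{N+8}-\frac{6(3N+14)}{(N+8)^2}\ . \label{kappa}
\end{equation}

\noindent
{\bf Theorem:}\\
For every $N\ge2$ there is $k_0$ with the following property. For each
$k\ge k_0$ there is a constant $S_k>0$ such that
\begin{equation}
D_{k,n}=\frac{S_k}{4k}\ \frac{\Gamma(n+\vk)}{\Gamma(\vk)}\
\Bigl(\frac{N+8}{96\pi^2}\Bigr)^n\,\bigl(1+o(1)\bigr)\qquad(n\to\infty)\ .
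\label{thm}
\end{equation}
Consequently the Borel transform $\sum_nD_{k,n}t^n/n!$ has radius of
convergence exactly $T$. It grows like $(T-t)^{-\vk}$ as $t\uparrow T$, and
$D_k$ is not Borel summable.

\medskip
The growth is not caused by our choice of the coupling. To see this, define a
coupling through the correlation function itself,
\[
g=-\frac1{\gamma_1}\,\frac{d}{d\log x^2}\log\bigl(|x|^{2k}G_k(x)\bigr)
\Big|_{|x|=1}=\la+O(\la^2)\ .
\]
The expansion of $D_k/F_k$ in powers of $g$ depends neither on the
renormalization scheme nor on the normalization of $\phi^k$.

\medskip\noindent
{\bf Corollary:}\\
For $k\ge k_0$ the Borel transform of this expansion has radius of convergence
at most $T$.

\medskip
Both statements rest on the following bounds. To state them, put
\[
P=-\tfrac16\int\sC_{0,1}(y)\,(\vp\cdot\vp)(y)\,dy\ ,\qquad
s(m,p)=\sum_{j\le p}R^j\,{\rm coeff}_{W^j}(JX^m)\ .
\]
Let $E_{m,\nu}$ be the supremum of the modulus of the coefficient of $\la^\nu$
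in $E(Y)$, over $\la$-independent insertions $Y$ with $m$ pairs and norm $1$.
In this definition the factor $e^{\eps\delta}$ is omitted from the norm.

\medskip\noindent
{\bf Proposition:}\\
a) For all sufficiently large $A$,
\begin{equation}
\sum_{m,l\ge1}m\,[\xi^{m-1}\hbar^l]_A\,\|U_{m,l}\|\le\frac CA\ ,\qquad
\sum_{l\ge2}|\beta_l|\frac{T^l}{(A)_l}\le\frac C{A^2}\ . \label{pa}
\end{equation}
b) Let $k$ be large and $A=k^{1.95}$. Put
$\eta_i=\min\bigl(1,k^{0.1}(k+i)/A\bigr)$ and $h(m)=\prod_{0\le i<m}\eta_i$.
Then $\cO=e^{k\la P}\sum\la^{m+l}Y_{m,l}$, with
\begin{equation}
\sum_{m,l}h(m)\,[\xi^m\hbar^l]_A\,\|Y_{m,l}\|\le C^k\ ,\qquad
\Bigl|\gamma-\frac{k^2\la}{48\pi^2}\Bigr|_A\le Ck^{-0.05}\ . \label{pb}
\end{equation}
c) There is an integer $A_0$ such that, for $m\ge1$ and $p=m+\nu$,
\begin{equation}
E_{m,\nu}\le C\,T^{-p}\,(p+A_0)!\ s(m,p)\ . \label{pc}
\end{equation}
d) For large $k$ and $A=k^{1.95}$,
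\begin{align}
|F_{k,n}|&\le(n+k)^{Ck}\,(A)_n\,T^{-n}&&\mbox{for all }n\ , \label{pd1}\\
|F_{k,n}|&\le C^kA^n&&\mbox{for }n\le k\ . \label{pd2}
\end{align}

\noindent
{\it Remarks:}\\
The point of (\ref{pd1}) is that $A+Ck$ is much smaller than $\vk$. So the
series in position space is smaller than (\ref{thm}) by a large power of $n$.
The hypothesis $N\ge2$ is used twice: in (\ref{margin}), and to have an
operator which does not mix with operators of lower dimension.

In parts A) and B) each kernel of the solution satisfies an inequality
\[
\mbox{damping}\times\mbox{norm}\ \le\ \mbox{sum of the norms of the terms
which produce it}\ .
\]
The damping is $|D-4|$ in A) and $d$ in B). We multiply by weights and sum. The
{\it cost} of a term of the equation on a given kernel is the weighted norm of
what it produces, after Lemma 1 has been applied, divided by the weighted norm
of that kernel. What is left of the damping after subtracting the costs is the
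{\it margin}. For critical terms the margin is only of the size of the weight
with $A+1$ in place of $A$. This is the reason for the shifts of $A$ in
Lemma 4.

\medskip\noindent
{\it Proof of the Proposition:}\\[.1cm]
A) {\bf The effective interaction.}\\[.1cm]
I) {\it Fixed loop order.} For large $m$, (\ref{U}) gives
\[
(2m-4)\|U_{m,l}\|\le\sum_i2(m-i)\,q_i\,\|U_{m-i,l}\|+s_m\ .
\]
By induction on $l$, the series $\sum s_m\xi^m$ converges for $\xi<X(W_c)$.
Multiply by $\xi^m$ and sum. Since $q(\xi)<1$, the series
$\sum_m\|U_{m,l}\|\xi^m$ converges in the same range. Hence the terms of loop
order $l$ contribute $O(A^{-l})$ to (\ref{pa}), even after multiplication by a
power of $m$.\\[.1cm]
II) {\it The main terms.} Give $U_{m,l}$ the weight $h_m[v]_A$, where
$v=\xi^{m-1}\hbar^l$ and $h_m=\eta^{\min(m,M)}$. The small constant $\eta$ is
fixed below. Give $\beta_l$ the weight of $U_{2,l}$. We first consider the
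terms
\[
\beta_1\la^2\pa_\la U+\tfrac12\Delta U+(V^0,U)+\beta\pa_\la V^0
\]
of (\ref{U}), leaving aside for the moment what enters the equation for $z_l$.
\begin{itemize}
\item A remainder with $m\ge M$ has damping at least $2m-4$. By Lemmas 3b) and
4b) its margin is at least $\eps_0m$ for large $A$. For $m=M$ the additional
factor $1/\eta$ multiplies a cost which is $O(1/A)$ by Lemma 3a).
\item A remainder with $m<M$ has damping at least $3$. Its costs are at most
$2+C\eta+C/(\eta A)$.
\item A critical term is annihilated by $\Delta$. By Lemma 4a) and b) it keeps
at least $(1-C\eta)h_m[v]_{A+1}$ of its weighted damping.
\item We count $\beta_l$ and $z_l$ with damping $1$. They act on other kernels
through $\beta\pa_\la V^0_m$ with $m\ge3$ and through $(V^0,\cdot)$,
respectively. The cost is $C\eta$.
\end{itemize}
We now fix $\eta$ so small that all margins are positive for large
$A$.\\[.1cm]
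III) {\it The other terms.} Fix $l_0\ge2$ and put
\[
x_L=\sum_{l_0<l\le L}\Bigl(\sum_mm\,[\xi^{m-1}\hbar^l]_{A+1}\|U_{m,l}\|
+|\beta_l|\frac{T^l}{(A+1)_l}\Bigr)\ ,
\]
which is finite by I). In the rest of this part, $O$-symbols may depend on
$l_0$ but $C$ does not. The terms of loop order above $l_0$ which are produced
by loop orders up to $l_0$ alone have weighted norm $O(A^{-l_0-1})$. By
Lemma 4a) and c), the other contributions of $\frac12(U,U)$ and
$(\beta-\beta_1\la^2)\pa_\la U$ are bounded by
\[
\bigl(C/A+O(A^{-2})\bigr)x_L+CA\,x_{L-1}^2\ .
\]
The equation for $z_l$ is taken at loop order $l+1$ and is divided by
$\beta_1l$. This multiplies the weighted norm of its right side by at most
$C(1+A/l)$. That right side consists of terms of the kinds just bounded, and of
$\Delta$ applied to a remainder, at cost $C/A$. Its source from the low orders
is $O(A^{-l_0-2})$. Altogether
\[
x_L\le O(A^{-l_0-1})+\bigl(C/l_0+O(A^{-1})\bigr)x_L+O(A^2)\,x_{L-1}^2\ .
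\]
Choose first $l_0$ and then $A$ large. Induction on $L$ gives $x_L=O(A^{-3})$
uniformly in $L$. Adding the low orders and renaming $A+1$ as $A$ proves
(\ref{pa}).

\medskip\noindent
B) {\bf The insertion.}\\[.1cm]
I) {\it Two cancellations.} We have $\cD P=\frac16\int c\,\vp\cdot\vp$ and
$\Delta P=0$. For $\cO=e^{k\la P}Y$, equation (\ref{O}) becomes
\[
(\cL+\beta\pa_\la+k+\gamma)Y+k\la(P,Y)+(k\la\,\cD P+Q)\,Y=0\ ,
\]
\[
Q=k\la(V,P)+\tfrac12k^2\la^2(P,P)+k\beta P\ .
\]
Write $\gamma=k^2\la/48\pi^2+\gamma'$. Each newly produced charged leg is split
by Lemma 1a). Consider a kernel with $m$ pairs and $e$ excited legs, so that
$d\ge2m+e$.

The vertex $\la V_2^0$ turns a ground leg into
$-\frac\la6\int c\,(\vp\cdot\vp)\phi$. This is $-\la\phi(0)\,\cD P$ plus a term
with an excited leg. The $k-e$ ground parts cancel against $k\la\,\cD P$, up to
$e\la\,\cD P$.

The term $k\la(P,\cdot)$ turns a ground leg into
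$-\frac{k\la}3\int c\,\sC_{0,1}\phi$. Differentiating $\int\sC_{0,r}^2$ with
respect to $\log r$ gives $\int c\,\sC_{0,1}=1/16\pi^2$. So the $k-e$ ground
parts cancel against $k^2\la/48\pi^2$, up to $ke\la/48\pi^2$.\\[.1cm]
II) {\it Weights.} We carry out the estimate with $A-1$ in the brackets, and
omit this shift from the notation. Give the kernel the weight
\[
h(m)\ k^{-0.2\min(e,e_0)}\ [\xi^m\hbar^l]_A\ ,\qquad e_0=\lceil k^{1/2}\rceil\ .
\]
Let $w_e$ be the factor by which the weight changes when an excited leg is
added. Let $e'$ be $e$ times the factor by which it changes when one is
removed. Then
\[
w_e\le k^{-0.2}+ek^{-0.5}\ ,\qquad e'\le\min(k,k^{0.2}e)\ ,
\]
\[
\eta_m\le k^{-0.85}(1+m/k)\ ,\qquad (A\eta_m)^{-1}\le k^{-1.1}\ .
\]
III) {\it The main terms.} These are $\beta_1\la^2\pa_\la$, the contractions
among pairs, and $V^0$ acting on pairs. If $\eta_{m-1}=1$, Lemma 3b) applies.
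Otherwise the contractions cost at most
$Cm^2/(A\eta_{m-1})\le Ck^{-0.1}m$ by Lemma 3a). The cost of $V^0$ is then
bounded by Lemma 3b) if $m\ge M$, and by $C\eta_m$ if $m<M$. So for large $k$ a
remainder has margin at least $\eps_1d$, with a constant $\eps_1>0$. A critical
term keeps, as in A), a fixed fraction of its weight at $A+1$.\\[.1cm]
IV) {\it The other terms.} By (\ref{pa}) and Lemmas 1 to 4, their costs are at
most $C$ times the following quantities.
\begin{center}
\begin{tabular}{ll}
contraction of a pair with a charged leg & $k^{-0.1}m$\\
$V^0_2$ on excited legs, and $e\la\,\cD P$ & $e'\eta_m$\\
$V^0_2$ on ground legs, excited part & $k\eta_mw_e$\\
$V^0-\la V^0_2$ on charged legs, and $k\la(V^0,P)$ & $k\eta_m\eta_{m+1}$\\
$(U,\cdot)$, $k\la(U,P)$, $k\beta P$ and $(\beta-\beta_1\la^2)\pa_\la$
& $(k+m)/A$\\
$k\la(P,\cdot)$ on ground legs, excited part & $k^2w_e/A$\\
$k\la(P,\cdot)$ on the other legs, and $ke\la/48\pi^2$ & $k(e'+m)/A$\\
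$k^2\la^2(P,P)$ & $k^2\eta_m/A$
\end{tabular}
\end{center}
By the inequalities in II), each entry is at most $Ck^{-0.05}(1+d)$. The term
in the first line vanishes on critical terms. All the others raise the order in
$\la$. By Lemma 4a) and c), their bounds therefore hold with the weight at
$A+1$ on the input.

Let $x_n$ be the sum of $|\gamma'|_A$ and of the weighted norm of
$Y-\phi(0)^k$ at $A+1$, including a factor $d$. Both are truncated at order
$n$. The part of depth zero of the equation is the equation for $\gamma'$,
which we count with damping $1$. The only nonlinear term is
$\gamma'(Y-\phi(0)^k)$, and Lemma 4a) applies to it. We obtain
\[
x_n\le Ck^{-0.05}(1+x_n)+Cx_{n-1}^2\ .
\]
Hence $x_n\le Ck^{-0.05}$ for all $n$. Since $k^{0.2e_0}\le C^k$, this proves
(\ref{pb}).

\medskip\noindent
C) {\bf Expectation values.}\\[.1cm]
Let $Z$ have $m\ge1$ pairs, and apply (\ref{E}) to $Y=(-\cD)^{-1}Z$, whose norm
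is at most $\|Z\|/2m$. Put $q_{i,0}=q_i$ and
$q_{i,l}=2b(i+1)\|U_{i+1,l}\|$ for $l\ge1$. Then
\begin{align}
2m\,E_{m,\nu}\le{}&a\,m(2m-2+N)\,E_{m-1,\nu}
+2m\sum_{i,l}q_{i,l}\,E_{m+i,\nu-i-l}\nonumber\\
&+\sum_{1\le l\le\nu}(\nu-l)\,|\beta_l|\,E_{m,\nu-l}\ , \label{rec}
\end{align}
where $E_{0,\nu}=\delta_{\nu0}$. Fix a large integer $A$, and put
$\Gamma_p=T^{-p}\Gamma(A+p)$. Let $h_m$ be as in A), with a small $\eta$. We
show by induction on $\nu$, and for fixed $\nu$ on $m$, that
\begin{equation}
E_{m,\nu}\le C_0\,h_m\,\Gamma_p\,s(m,p)\times
\begin{cases}(A+p)/A\ ,&m=1\ ,\\ 1\ ,&m\ge2\ .\end{cases} \label{ind}
\end{equation}
The constant $C_0$ is chosen to cover $m=1$, $\nu=0$. The weights
$\sigma(j,l)=R^j\,\Gamma_{p-l}\,1_{j+l\le p}$ are admissible. For them
$[\xi^{m'}\hbar^l]=\Gamma_{p-l}\,s(m',p-l)$, so Lemma 3 applies to (\ref{rec}).
We measure the terms of (\ref{rec}) in units of $C_0h_m\Gamma_ps(m,p)$.

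For $j\le p-l$ we have $\Gamma_{p-l}\le\Gamma_p\,T^l/(A+j)_l$. Moreover, for
$l\le\nu$,
\[
\frac{A+p-l}A\,\Gamma_{p-l}\le\frac{T^l\,\Gamma_p}{(A)_l}\ ,\qquad
(\nu-l)\,\frac{A+p-l}A\,\Gamma_{p-l}\le(A+1)\frac{T^l\,\Gamma_p}{(A)_l}
\quad(l\ge2)\ .
\]
By (\ref{pa}), the terms with $q_{i,l}$, $l\ge1$, and with $\beta_l$, $l\ge2$,
thus contribute at most $Cm/A$.

Let $m\ge2$. The term with $\beta_1$ contributes at most $2$. For $m\ge M$ the
remaining terms are covered by Lemma 3b), as in A). For $2\le m<M$ they
contribute $C\eta+C/(\eta A)$. This includes the case $m=2$, since
$(A+p-1)\Gamma_{p-1}/A=T\,\Gamma_p/A$. In all cases the total is below $2m$.

Let $m=1$ and $\nu\ge1$. We need the total to be at most $2(A+\nu+1)/A$. The
term with $\beta_1$ contributes at most $2(\nu-1)/A$, and the rest at most
$C\eta+C/A$. This proves (\ref{ind}), and with it (\ref{pc}).

\medskip\noindent
D) {\bf The correlation function.}\\[.1cm]
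I) {\it All orders.} Write $\cO_x\bar\cO_0=\sum\la^{m+l}\Psi_{m,l}$, where
$\Psi_{m,l}$ has $m$ pairs besides the $k$ pairs $\phi\,\bar\phi$. Put
$\tilde h(m)=m!/(A)_m=\prod_{i<m}(i+1)/(A+i)$. The factor with index $i$ is at
most $\eta_{\lfloor i/2\rfloor}$. Hence $\tilde h(m)\le h(m_1)h(m_2)$ whenever
$m\ge m_1+m_2$. By (\ref{pb}) and Lemma 4a), in the norm of part c),
\[
\sum_{m,l}\tilde h(m)\,[\xi^m\hbar^l]_A\,\|\Psi_{m,l}\|\le C^k\ .
\]
The contribution of $\Psi_{m,l}$ to the order $n\ge m+l$ is bounded by
(\ref{pc}) with $p=n+k-l$. We use
\[
s(m+k,p)\le X(R)^k\,s(m,n-l)\le
X(R)^k\,T^{-l}(A+n-l)_l\,[\xi^m\hbar^l]_A\ ,
\]
\[
(p+A_0)!\le(n-l)!\,(n+k+A_0)^{k+A_0}\ ,\qquad
(n-l)!\,(A+n-l)_l\le(A)_n\,\tilde h(m)\ .
\]
So the coefficient of $\la^n$ in $E(\cO_x\bar\cO_0)$ is at most
$(n+k)^{Ck}(A)_nT^{-n}$. Take $|x|=n+2$ in (\ref{fact}) and solve (\ref{CS})
for $F_k$ up to order $n$. By (\ref{pa}), (\ref{pb}) and Lemma 4, the operator
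$\cH$ has norm at most $Ck$ for $|\cdot|_A$. This step therefore costs another
factor $(n+k)^{Ck}$, and (\ref{pd1}) follows.\\[.1cm]
II) {\it Orders $n\le k$.} Let $|x|=1$, and truncate all series at order $n$.
The double insertion $\Psi$ at scale $e^\tau$, written as a series in the
running coupling, obeys
\[
\pa_\tau\Psi=(\cL+\beta\pa_\la+2k+2\gamma)\Psi\ .
\]
At $\tau_0=-\log(n+2)$ it is the product of the two insertions. At $\tau=0$ we
have $E(\Psi)=k!\,(4\pi^2)^{-k}F_k$.

A kernel of $\Psi$ of order $\nu$ has $m\le\nu$ pairs, $i\le k$ legs $\phi$ and
$i$ legs $\bar\phi$. We now let $\delta$ be the sum of the lengths of the
pairs, the distances of the legs $\phi$ from $e^{-\tau}x$, and the distances of
the legs $\bar\phi$ from $0$. We give the kernel the weight
\[
t^\nu\,k^{1.1m}\,(ke^{2\tau})^i\ ,\qquad t=\min(aR,T/2)/A\ .
\]
For $m+l\le k$ we have $t^{m+l}k^{1.1m}\le h(m)[\xi^m\hbar^l]_A$. By (\ref{pb})
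the initial norm is thus at most $C^k(ke^{2\tau_0})^k$. The terms of the
equation increase the logarithm of the norm at the following rates.
\begin{itemize}
\item Rescaling, together with the $\tau$-dependence of the weight, does not
increase it. The term $2k$ has rate $2k$.
\item A kernel has at most $4k$ legs. So contractions which involve a pair have
rate at most $Ck^2/k^{1.1}=Ck^{0.9}$.
\item By (\ref{pa}) and (\ref{pb}), the terms $(V,\cdot)$, $\beta\pa_\la$ and
$2\gamma$ have rate at most $Ck^{0.15}$.
\item If a leg $\phi$ is contracted with a leg $\bar\phi$, their two distances
add up to at least $e^{-\tau}-1$. These contractions have rate at most
$Ck\,e^{-2\tau}\exp(-\eps e^{-\tau})$. Its integral over $\tau<0$ is at most
$Ck$.
\end{itemize}
Since $|\tau_0|\le\log(k+2)$, Gronwall's inequality bounds the norm at $\tau=0$
by $C^kk^k$. By (\ref{pc}), $E_{m+i,n-\nu}\le C^kk^{m+i+n-\nu}$. As
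$k\le1/t$, the coefficient of $\la^n$ in $E(\Psi)$ is at most
$C^kk^kt^{-n}$. Dividing by $k!$ gives (\ref{pd2}). \qed

\noindent
{\it Proof of the Theorem:}\\
Let $k$ be large and $A=k^{1.95}$. For $0<A_1<A_2$ we will use
\begin{equation}
\frac{(A_1)_n}{(A_2)_n}\le\Bigl(1+\frac n{A_2}\Bigr)^{-(A_2-A_1)}\ .
\label{ratio}
\end{equation}
Together with (\ref{pd1}) this gives $|F_k|_{\vk/2}\le e^{Ck\lo{g} k}$.\\[.1cm]
I) {\it Reduction to a constant.} For the norm $|\cdot|_{3\vk/4}$, the operator
$\frac12\beta_1\la^2\pa_\la+k^2\la/48\pi^2$ has norm
\[
\sup_n\frac{n+2k^2/(N+8)}{n+3\vk/4}\ ,
\]
which tends to $4/3$ as $k\to\infty$. By (\ref{pa}) and (\ref{pb}) the rest of
$\cH$ tends to zero in norm. So $\cH$ has norm less than $2$, and
$\Phi_1(-\cH)F_k$ has finite norm. Its coefficients are therefore
$o((\vk)_nT^{-n})$. By (\ref{Adler}) it remains to study
$\chi=(1-\cH)^{-1}F_k$. Define $\Theta_0$, with $\Theta_0(0)=0$, by
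\[
\frac{2-2\gamma}\beta=\frac T{\la^2}-\frac\vk\la-\Theta_0'\ ,
\]
and put $\Theta=\Theta_0+\log(\beta_1\la^2/\beta)$. By (\ref{pa}),
$|\beta/\beta_1\la^2-1|_A\le C/A$. With (\ref{pb}) this gives
$|\la^2\Theta_0'|_A\le C$. Hence $|\Theta_0|_A$ and $|\Theta|_A$ are at most
$CA$. The series $\tilde\chi=e^{\Theta_0}\chi$ solves
\[
(T-\vk\la-\la^2\pa_\la)\,\tilde\chi=Tf\ ,\qquad f=e^\Theta F_k\ .
\]
The solution is
\[
\tilde\chi_n=(\vk)_n\,T^{-n}\sum_{i\le n}\frac{f_iT^i}{(\vk)_i}\ .
\]
Since $|f|_{\vk/2}\le e^{CA}$, the sum converges absolutely, to a limit $S_k$.

Multiplying $\tilde\chi$ by a series $u=1+O(\la)$ with $|u|_\vk<\infty$ does
not change this limit. Indeed $(\vk)_{n-i}/(\vk)_n$ is at most $1/(\vk)_i$, and
tends to zero for each $i\ge1$, so dominated convergence applies. With
$u=e^{-\Theta_0}$ we get $\chi_nT^n/(\vk)_n\to S_k$. It remains to prove that
$S_k>0$.\\[.1cm]
II) {\it The series $F_k$ near the saddle point.} Put
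$n_1=\lfloor k^{1.98}\rfloor$. Let $F^*$ and $\Theta^*$ be the truncations of
$F_k$ and $\Theta$ at order $n_1$. We claim that, locally uniformly in $\zeta$,
\begin{equation}
F^*(\zeta/k^2)\to e^{\rho_0\zeta}\qquad(k\to\infty)\ . \label{lim}
\end{equation}
Each coefficient converges by Lemma 5, so we only need a summable bound. For
large $n$, (\ref{pd2}) gives $|F_{k',n}|\le C^nn^{1.95n}$ at the $2n+1$ points
$k'=n,\dots,3n$. By Lemma 5 and Lagrange interpolation, for every $k$,
\[
|F_{k,n}|\le C^nn^{1.95n}\ \frac{(2k+6n)^{2n}}{(2n)!}
\le C^nn^{-0.05n}(k+n)^{2n}\ .
\]
For $n\le k^{1.01}$ this is at most $(Cn^{-0.03}k^2)^n$. For
$k^{1.01}<n\le n_1$ we have $(n+k)^{Ck}\le2^n$, and (\ref{pd1}) gives
$|F_{k,n}|\le(Ck^{-0.02}k^2)^n$. This proves (\ref{lim}).\\[.1cm]
III) {\it Positivity of the constant.} Since $A+n_1\le\vk/2$, we have
$|\Theta^*(\la)|\le|\Theta|_A\le CA$ for $|\la|\le2T/\vk$. Also $k^2/\vk$
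converges and $A=o(\vk)$. So Lemma 6 applies to $f^*=e^{\Theta^*}F^*$, and
\[
\sum_i\frac{f^*_iT^i}{(\vk)_i}\ge e^{-CA}\ .
\]
The series $f$ and $f^*$ agree up to order $n_1$. Both have norm at most
$e^{CA}$ for $|\cdot|_{\vk/2}$. By (\ref{ratio}), the last sum differs from
$S_k$ by at most
\[
e^{CA}(1+n_1/\vk)^{-\vk/2}\le e^{CA-n_1/4}\ .
\]
Since $n_1/A\to\infty$, we conclude that $S_k>0$ for all large $k$. This proves
(\ref{thm}). The statements on the Borel transform follow by comparison with
the binomial series of $(1-t/T)^{-\vk}$. \qed

\noindent
{\it Proof of the Corollary:}\\
Put $B=3\vk/4$. In the Banach algebra with norm $|\cdot|_B$ the element $\la$
has spectral radius zero, and polynomials are dense. So evaluation at $\la=0$
is the only character, and $F_k$ is invertible. By step I) above, the
coefficients of $D_k/F_k$ also obey (\ref{thm}). In particular
$|D_k/F_k|_{B+1}=\infty$.

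By (\ref{CS}), $g=\cH F_k/(\gamma_1F_k)$. So $g=\la u$ with $u(0)=1$ and
$|u|_{B+1}<\infty$. Then $|u-1|_{B+1+i}=O(1/i)$, and $|u^i|_{B+1+i}$ is bounded
in $i$. Hence $|g^i|_{B+1}\le{\rm const}\cdot T^i/(B+1)_i$. If the expansion of
$D_k/F_k$ in $g$ had Borel radius larger than $T$, these bounds would give
$|D_k/F_k|_{B+1}<\infty$, a contradiction. \qed

\section*{References}

\begin{itemize}
\item[{[BCMR]}] G. Badel, G. Cuomo, A. Monin and R. Rattazzi, The epsilon
expansion meets semiclassics, JHEP {\bf 11}, 110 (2019).
\item[{[BD]}] M. C. Berg\`ere and F. David, Ambiguities of renormalized
$\phi^4_4$ field theory and the singularities of its Borel transform, Phys.
Lett. {\bf B135}, 412 (1984).
\item[{[Be]}] M. Beneke, Renormalons, Phys. Rep. {\bf 317}, 1--142 (1999).
\item[{[BK]}] D. Brydges and T. Kennedy, Mayer expansions and the
Hamilton--Jacobi equation, J. Stat. Phys. {\bf 48}, 19--49 (1987).
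\item[{[CPR]}] C. de Calan, D. Petritis and V. Rivasseau, Local existence of
the Borel transform in Euclidean massless $\phi^4_4$, Commun. Math. Phys.
{\bf 101}, 559--577 (1985).
\item[{[CR]}] C. de Calan and V. Rivasseau, Local existence of the Borel
transform in Euclidean $\phi^4_4$, Commun. Math. Phys. {\bf 82}, 69--100
(1981).
\item[{[DFR]}] F. David, J. Feldman and V. Rivasseau, On the large order
behavior of $\phi^4_4$, Commun. Math. Phys. {\bf 116}, 215--233 (1988).
\item[{[DM]}] G. V. Dunne and M. Meynig, Instantons or renormalons? A comment
on $\phi^4_4$ theory in the MS scheme, arXiv:2111.15554.
\item[{[GMR]}] A. Giuliani, V. Mastropietro and S. Rychkov, Gentle
introduction to rigorous renormalization group: a worked fermionic example,
JHEP {\bf 01}, 026 (2021).
\item[{[GN]}] D. Gross and A. Neveu, Dynamical symmetry breaking in
asymptotically free field theories, Phys. Rev. {\bf D10}, 3235 (1974).
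\item[{[Ke]}] G. Keller, Local Borel summability of Euclidean $\Phi^4_4$: a
simple proof via differential flow equations, Commun. Math. Phys. {\bf 161},
311--323 (1994).
\item[{[KK1]}] G. Keller and Ch. Kopper, Perturbative renormalization of
composite operators via flow equations I, Commun. Math. Phys. {\bf 148},
445--467 (1992).
\item[{[KK2]}] G. Keller and Ch. Kopper, Perturbative renormalization of
massless $\phi^4_4$ with flow equations, Commun. Math. Phys. {\bf 161},
515--532 (1994).
\item[{[KKS]}] G. Keller, Ch. Kopper and M. Salmhofer, Perturbative
renormalization and effective Lagrangians in $\Phi^4_4$, Helv. Phys. Acta
{\bf 65}, 32--52 (1992).
\item[{[Ko]}] Ch. Kopper, On the local Borel transform of perturbation theory,
arXiv:0902.2483.
\item[{[KT]}] J. R. Kirkwood and L. E. Thomas, Expansions and phase
transitions for the ground state of quantum Ising lattice systems, Commun.
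Math. Phys. {\bf 88}, 569--580 (1983).
\item[{[La]}] B. Lautrup, On high order estimates in QED, Phys. Lett.
{\bf B69}, 109 (1977).
\item[{[Li]}] L. N. Lipatov, Divergence of the perturbation theory series and
the quasiclassical theory, Sov. Phys. JETP {\bf 45}, 216--223 (1977).
\item[{[MNRS]}] J. Magnen, F. Nicol\`o, V. Rivasseau and R. S\'en\'eor, A
Lipatov bound for $\phi^4_4$ Euclidean field theory, Commun. Math. Phys.
{\bf 108}, 257--289 (1987).
\item[{[Pa]}] G. Parisi, Singularities of the Borel transform in
renormalizable theories, Phys. Lett. {\bf B76}, 65 (1978).
\item[{[Po]}] J. Polchinski, Renormalization and effective Lagrangians, Nucl.
Phys. {\bf B231}, 269--295 (1984).
\item[{[Ri]}] V. Rivasseau, From Perturbative to Constructive Renormalization,
Princeton University Press (1991).
\item[{[Sh]}] A. M. Shalaby, Instanton versus renormalon dominance in the
large-order behavior of $O(N)$-symmetric $\phi^4$ theory, arXiv:2611.35873.
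\item[{[Su]}] I. M. Suslov, High orders of perturbation theory: are renormalons
significant?, arXiv:hep-ph/0002051.
\item[{[tH]}] G. 't Hooft, Can we make sense out of ``Quantum
Chromodynamics''?, in: The Whys of Subnuclear Physics (Erice 1977),
A. Zichichi ed., Plenum Press, New York (1979).
\end{itemize}

\end{document}
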